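# Constant-depth approximability of all finite CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite family $\mathcal F$ of predicates defines a constraint satisfaction problem Max-CSP$(\mathcal F)$. Its $(\gamma,\beta)$-approximation version asks whether some assignment satisfies a $\gamma$ fraction of the constraints, or none satisfies more than a $\beta$ fraction.

We classify these problems for constant-depth circuits, and show that the dividing line is the basic linear programming relaxation. If the relaxation separates $\gamma$ from $\beta$, the problem has circuits of polynomial size and depth four. Otherwise, for every $\varepsilon>0$, depth-$d$ circuits for the $(\gamma-\varepsilon,\beta+\varepsilon)$ version need size $2^{n^{\Omega(1/d)}}$. The lower bound is unconditional and holds on instances of bounded degree. In particular, $\mathsf{AC}^0$ cannot estimate the maximum cut to a factor better than $1/2$, or the minimum vertex cover to a factor better than $2$, and it cannot distinguish nearly satisfiable unique games from highly unsatisfiable ones.

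The proof uses only one property of circuits: a bound on the second level of their Fourier spectrum. We plant a solution described by points on a torus, and integrate by parts along the paths of a hypergraph of large girth.

## 1 Introduction

This paper determines how well circuits of constant depth can estimate the value of a constraint satisfaction problem (CSP). We first describe the problems and the model, then review what was known and state the results.

### 1.1 CSPs

Fix integers $q,k\ge2$ and a family $\mathcal F$ of predicates $f:[q]^k\to\{0,1\}$. A *constraint* applies a predicate of $\mathcal F$ to $k$ distinct variables. An *instance* $\Phi$ is a nonempty multiset of constraints. Its *value* $\mathrm{val}(\Phi)$ is the largest fraction of them that one assignment satisfies. For $0\le\beta<\gamma\le1$, the problem $(\gamma,\beta)$-Max-CSP$(\mathcal F)$ is to accept if $\mathrm{val}(\Phi)\ge\gamma$ and reject if $\mathrm{val}(\Phi)\le\beta$.

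### 1.2 Constant-depth circuits

Our circuits have AND and OR gates of unbounded fan-in, with negations at the inputs. The size is the number of gates. Let $\mathcal C_n$ be the set of all constraints on $n$ variables. The input is the indicator vector in $\{0,1\}^{\mathcal C_n}$ of an instance without repeated constraints. For Max-Cut this is essentially the adjacency matrix.

Such circuits cannot count exactly, but they can count approximately [Ajt83]. Lower bounds for parity and majority therefore do not settle what they can approximate.

### 1.3 Past work

Approximability of CSPs has been classified in several models. For polynomial time, Raghavendra [Rag08] showed that a semidefinite relaxation is optimal under the Unique Games Conjecture, a proof of which was recently announced [Ope26]. Yoshida [Yos11] showed that the basic LP is optimal for constant-query algorithms on instances of bounded degree. Chou, Golovnev, Sudan and Velusamy [CGSV24] gave a dichotomy for sketching. The basic LP is also the threshold for multi-pass streaming [FMW26a] and for single-pass streaming in sublinear space [FMW26b, STV26, ABF26].

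For constant-depth circuits we know only of partial results.

- The right-hand sides of a random satisfiable 3XOR instance on an expander are $\Omega(n)$-wise independent. Braverman's theorem [Bra10] then shows that $(1,\frac12+\varepsilon)$-Max-3XOR is hard. Gadgets transfer this to other problems with a loss, for instance to Max-Cut at ratio $16/17$ [Hås01].
- Yoshida and Zhang [YZ26], following work on sensitivity by Fleming and Yoshida [FY24], showed that $\mathsf{AC}^0$ cannot *output* a nearly satisfying assignment of a satisfiable 3-CNF. That argument concerns the search problem.
- Chen and Flum [CF16] proved inapproximability of parameterized clique.
- Moitra, Mossel and Sandon [MMS20] showed that $\mathsf{AC}^0$ cannot recover the root label of a noisy broadcast on a tree.

To our knowledge, it was open whether $\mathsf{AC}^0$ can estimate the value of Max-Cut better than the trivial factor $1/2$, and no classification of all CSPs was known.

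### 1.4 Results

**Theorem 1.1 (Succinct version).** For every $\mathcal F$ and $0\le\beta<\gamma\le1$, one of the following holds.

1. $(\gamma,\beta)$-Max-CSP$(\mathcal F)$ has circuits of depth four and polynomial size.
2. For every $\varepsilon>0$, depth-$d$ circuits for $(\gamma-\varepsilon,\beta+\varepsilon)$-Max-CSP$(\mathcal F)$ need size $2^{n^{\Omega(1/d)}}$.

The second case holds exactly when the basic LP has integrality gaps approaching $(\gamma,\beta)$.

The lower bound is uniform in $d$. In the second case, polynomial-size circuits therefore need depth $\Omega(\log n/\log\log n)$, as they do for parity.

**Theorem 1.2.** For every small $\varepsilon>0$, each of the following tasks needs depth-$d$ circuits of size $2^{n^{\Omega(1/d)}}$:

1. distinguishing graphs with Max-Cut value at least $1-\varepsilon$ from those with value at most $\frac12+\varepsilon$;
2. distinguishing unique games over $[q]$ with value at least $1-\varepsilon$ from those with value at most $\frac1q+\varepsilon$;
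3. distinguishing graphs with a vertex cover of size $(\frac12+\varepsilon)n$ from those whose vertex covers all have size at least $(1-\varepsilon)n$.

### 1.5 Contrast with dichotomies in other models

The first task in Theorem 1.2 is solvable in polynomial time [GW95]. So our threshold differs from the polynomial-time one, and the reductions that prove NP-hardness are not a route to it.

The threshold agrees with the query and streaming thresholds, but those lower bounds do not apply to circuits. A circuit reads the whole instance, and can inspect every path of logarithmic length in our hard instances.

Bounded independence does not suffice either. A graph of minimum degree three has a cycle of length $O(\log n)$, so a planted cut gives only logarithmic independence. In general, logarithmic independence plus noise does not fool $\mathsf{AC}^0$ [DILV24].

### 1.6 Overview of our analysis

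**The algorithm.** The basic LP maximizes a concave function of one distribution per variable. A constant number of rounds of stochastic gradient ascent approximates the optimum. Each step needs only a random constraint containing a given variable, and a DNF can select one.

**The hard distributions.** Consider Max-Cut. Fix a graph of large constant degree and logarithmic girth that has no large cut. The NO instance keeps each edge independently with probability $p$.

For the YES instance, place every vertex at a random point of a circle. Keep an edge $e$ with probability $p(1-\theta+\theta K_e)$, where $K_e$ is a smooth density concentrated on nearly antipodal pairs. For $\theta$ close to $1$, cutting the circle in half cuts almost all of the kept edges. For a general CSP, a torus replaces the circle, and the LP solution specifies how to permute its coordinates along each constraint.

**Indistinguishability.** We differentiate the acceptance probability in $\theta$ and integrate by parts in the hidden positions. The derivative of $K_e$ at one endpoint is minus its derivative at the other, so each integration by parts moves the derivative one edge further. After $L$ steps we have a sum, over paths of length $L$, of derivatives of the circuit of order $L+1$.

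Fourier bounds of that order would be useless. However, each interior edge of a path comes with the factor $p\theta K_e$, which is at most a fixed fraction $\lambda<1$ of the probability of keeping that edge. So the interior derivatives can be removed, at a gain of $\lambda$ each. What remains is a second derivative in the two end edges. Large girth ensures that each pair of end edges occurs only once, and Tal's bound on the second Fourier level [Tal17] finishes the proof.

**Sources of the techniques.** Building planted and null instances from random lifts with matching one-variable marginals follows [Yos11, CGSV24, FMW26a]. Enlarging the alphabet to make these marginals uniform is from [Yos11, FMW26a]. Fooling circuits through their second Fourier level is due to Raz and Tal [RT22]; see also [CHLT19]. Bansal and Sinha [BS21] combined Fourier growth with Gaussian interpolation and integration by parts. That noise along a path hides information from $\mathsf{AC}^0$ is the theme of [MMS20]. The new steps here are the torus model, the expansion along paths, and its reduction to level two.

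### 1.7 Structure of the rest of the paper

Section 2 collects the tools, and Section 3 states the results in full. Section 4 gives the algorithm. Section 5 derives the lower bounds from a theorem about a detection problem, which Section 6 proves.

## 2 Preliminaries

We write $\Delta([q])$ for the set of distributions on $[q]$, and $\mathbb T=\mathbb R/\mathbb Z$ for the circle. The *degree* of a variable is the number of constraints containing it.

### 2.1 The basic LP

A solution of the basic LP for $\Phi$ consists of a distribution $x_v\in\Delta([q])$ for each variable $v$, and a distribution $y_C$ on $[q]^k$ for each constraint $C=(f,(v_1,\dots,v_k))$. The $i$-th marginal of $y_C$ must equal $x_{v_i}$. The objective is the average over $C\in\Phi$ of $\mathbb E_{a\sim y_C}f(a)$. We denote the optimum by $\mathrm{lp}(\Phi)$. It is attained at a rational solution, and $\mathrm{lp}(\Phi)\ge\mathrm{val}(\Phi)$.

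### 2.2 Fourier analysis

For $g:\{0,1\}^E\to\{0,1\}$ and $S\subseteq E$, let $\widehat g(S)=\mathbb E_b[g(b)(-1)^{\sum_{e\in S}b_e}]$ with $b$ uniform. Define
$$\Lambda(g)=\max_\rho\sum_{|S|=2}\bigl|\widehat{g|_\rho}(S)\bigr|,$$
where $\rho$ ranges over all restrictions, including the empty one. Restricting $g$ does not increase $\Lambda$.

Let $F$ be the multilinear extension of $g$, and let $\partial_e$ denote the derivative in coordinate $e$. Thus $F(\mu)$ is the mean of $g$ on independent bits with means $\mu_e$. For $e\ne e'$ we have $\partial_e\partial_{e'}F(\frac12,\dots,\frac12)=4\widehat g(\{e,e'\})$. The next lemma is the usual way to move the base point [RT22, CHLT19].

**Lemma 2.1.** If $0<\kappa<\frac12$ and $\mu\in[\kappa,1-\kappa]^E$, then $\sum_{e\ne e'}|\partial_e\partial_{e'}F(\mu)|\le2\Lambda(g)/\kappa^2$. The sum is over ordered pairs.

*Proof.* Choose a restriction $\rho$ independently in each coordinate. Leave $e$ free with probability $2\kappa$, fix it to $1$ with probability $\mu_e-\kappa$, and otherwise fix it to $0$. Let $F_\rho$ be the multilinear extension of $g|_\rho$. By multilinearity,
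$$F(\mu+2\kappa z)=\mathbb E_\rho F_\rho(\tfrac12\mathbf 1+z).$$
Differentiating twice at $z=0$ gives $4\kappa^2\sum_{e\ne e'}|\partial_e\partial_{e'}F(\mu)|\le8\Lambda(g)$. ∎

### 2.3 Two results on circuits

**Theorem 2.2 ([Tal17]).** There is an absolute constant $A$ such that every $g$ computed in size $S\ge2$ and depth $d$ has $\Lambda(g)\le(A\log S)^{2d}$.

Tal bounds the sum of the absolute values of the level-two coefficients by $O(\log S)^{2(d-1)}$. The statement above follows because a restriction increases neither size nor depth.

**Theorem 2.3 ([Ajt83]; see also [Vio09]).** There are depth-three circuits of size $\mathrm{poly}(s)$ on $s$ bits that accept if at least $2s/3$ of the bits are $1$, and reject if at most $s/3$ are.

## 3 Results

### 3.1 The gap set

**Definition 3.1.** $\mathrm{Gap}(\mathcal F)$ is the set of pairs $(\gamma,\beta)$ such that, for every $\varepsilon>0$, some instance $\Phi$ has $\mathrm{lp}(\Phi)\ge\gamma-\varepsilon$ and $\mathrm{val}(\Phi)\le\beta+\varepsilon$.

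### 3.2 The dichotomy for constant-depth circuits

The following is the full form of Theorem 1.1.

**Theorem 3.2.** Let $0\le\beta<\gamma\le1$.

1. If $(\gamma,\beta)\notin\mathrm{Gap}(\mathcal F)$, then $(\gamma,\beta)$-Max-CSP$(\mathcal F)$ has circuits of depth four and polynomial size.
2. If $(\gamma,\beta)\in\mathrm{Gap}(\mathcal F)$ and $0<\varepsilon<(\gamma-\beta)/2$, then there is $c>0$ with the following property. For all large $n$ and all $d$, every depth-$d$ circuit for $(\gamma-\varepsilon,\beta+\varepsilon)$-Max-CSP$(\mathcal F)$ has size $2^{\Omega(n^{c/d})}$. The constant in the $\Omega$ is absolute.

Part 1 is proved in Section 4. Part 2 follows from a statement about arbitrary Boolean functions.

**Theorem 3.3.** Under the hypotheses of Part 2, there is $c>0$ such that for all large $n$ there are distributions $\mathcal Y$ and $\mathcal N$ on $\{0,1\}^{\mathcal C_n}$ with the following properties.

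1. Both are supported on instances of degree $O(1)$.
2. $\Pr_{\mathcal Y}[\mathrm{val}\ge\gamma-\varepsilon]\ge0.98$ and $\Pr_{\mathcal N}[\mathrm{val}\le\beta+\varepsilon]\ge0.98$.
3. Every $g:\{0,1\}^{\mathcal C_n}\to\{0,1\}$ satisfies $|\mathbb E_{\mathcal Y}g-\mathbb E_{\mathcal N}g|\le n^{-c}\Lambda(g)$.

*Proof of Theorem 3.2, Part 2.* A correct circuit $g$ has $\mathbb E_{\mathcal Y}g-\mathbb E_{\mathcal N}g\ge0.96$. By Theorems 3.3 and 2.2, its size $S$ satisfies $(A\log S)^{2d}\ge n^c/2$. Hence $\log S\ge n^{c/(2d)}/(2A)$. ∎

By averaging, the same bound holds for randomized circuits with error $1/3$.

### 3.3 Approximation resistance and examples

Let $\rho(\mathcal F)$ be the infimum of $\mathrm{val}(\Phi)$ over all instances. It is the trivial lower estimate of the value.

**Corollary 3.4.** Suppose $\rho(\mathcal F)<1$ and every $f\in\mathcal F$ has a distribution on $f^{-1}(1)$ with uniform marginals. Then for every small $\varepsilon>0$, the problem $(1-\varepsilon,\rho(\mathcal F)+\varepsilon)$-Max-CSP$(\mathcal F)$ needs depth-$d$ size $2^{n^{\Omega(1/d)}}$.

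*Proof.* These distributions show that every instance has $\mathrm{lp}(\Phi)=1$. So $(1,\rho(\mathcal F))\in\mathrm{Gap}(\mathcal F)$. ∎

The hypothesis holds for Max-Cut and for unique games. The complete graph on $r$ vertices has cut value at most $\frac r{2(r-1)}$. The unique game with the $q$ constraints $x-y\equiv j\pmod q$ on one pair of variables has value $1/q$. This proves Parts 1 and 2 of Theorem 1.2. Part 3 is proved in Section 5.5.

**Remark 3.5 (Perfect completeness).** The loss of $\varepsilon$ in $\gamma$ is necessary for an exponential bound. For fixed $\beta<1$, ball growing shows that a graph of cut value at most $\beta$ has an odd cycle of length $O(\log n)$. Iterated matrix multiplication detects such a cycle in depth $O(d)$ and size $n^{O((\log n)^{1/d})}$.

**Remark 3.6 (Parity gates).** It is conjectured in [CHLT19] that polynomials of degree $t$ over $\mathbb F_2$ have $\Lambda=O(t^2)$. With the Razborov–Smolensky approximation, that conjecture and Theorem 3.3 would extend the dichotomy to $\mathsf{AC}^0[\oplus]$. The recent bounds of [CHL+26] control signed sums of Fourier coefficients, whereas we need absolute values. We claim no lower bound for $\mathsf{AC}^0[\oplus]$.

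## 4 A constant-depth approximation algorithm

Local algorithms for the basic LP are known in other models [Yos11, FMW26a]. We give a short version that needs no degree bound. It is based on online gradient ascent [Zin03].

For $x=(x_1,\dots,x_k)\in\Delta([q])^k$, let $\Gamma_f(x)$ be the maximum of $\mathbb E_yf$ over distributions $y$ with these marginals. For $x=(x_v)_v$, let $x_C$ be its restriction to the variables of $C$, and let $\Gamma(x)$ be the average of $\Gamma_f(x_C)$ over the constraints of $\Phi$. Then $\mathrm{lp}(\Phi)=\max_x\Gamma(x)$.

By LP duality,
$$\Gamma_f(x)=\min\Bigl\{\sum_i\langle w_i,x_i\rangle:\ \sum_iw_i(a_i)\ge f(a)\text{ for all }a\in[q]^k\Bigr\}.$$
The feasible polyhedron does not depend on $x$. Taking one point from each of its minimal faces, we can choose a minimizer $w^f(x)$ from a fixed finite set. So $\|w_i^f(x)\|_2\le G$ for a constant $G=G(\mathcal F)\ge1$. Moreover, for all $x'$,
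$$\Gamma_f(x')-\Gamma_f(x)\le\sum_i\langle w_i^f(x),x'_i-x_i\rangle.\tag{1}$$

**Algorithm 1.** The parameter is $T$, and the step size is $\eta=\sqrt{2/T}/G$. Variables in no constraint are ignored.

1. Let $x_v^1$ be uniform for every $v$.
2. For $t=1,\dots,T$ and each $v$, independently sample a uniform constraint $C\in\Phi$ containing $v$. Suppose $C$ has predicate $f$ and contains $v$ in position $i$. Set $h_v^t=w_i^f(x_C^t)$, and let $x_v^{t+1}$ be the Euclidean projection of $x_v^t+\eta h_v^t$ onto $\Delta([q])$.
3. Sample a uniform $\tau\in[T]$ and a uniform $C\in\Phi$, with predicate $f$. Output $Z=\Gamma_f(x_C^\tau)\in[0,1]$.

### 4.1 Analysis of the algorithm

**Lemma 4.1.** We have $\mathrm{lp}(\Phi)-kG\sqrt{2/T}\le\mathbb EZ\le\mathrm{lp}(\Phi)$. The output can be computed by examining at most $k^T$ of the sampled constraints, chosen adaptively.

*Proof.* We have $\mathbb EZ=\frac1T\sum_t\mathbb E\,\Gamma(x^t)\le\mathrm{lp}(\Phi)$. Let $x^*$ maximize $\Gamma$. Projection does not increase the distance to $x^*_v$, so
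$$\|x_v^{t+1}-x_v^*\|^2\le\|x_v^t-x_v^*\|^2-2\eta\langle h_v^t,x_v^*-x_v^t\rangle+\eta^2G^2.$$
The simplex has squared diameter $2$. Summing over $t$ gives
$$\sum_t\langle h_v^t,x_v^*-x_v^t\rangle\le\frac1\eta+\frac{T\eta G^2}2=G\sqrt{2T}.$$

Now average (1) over the constraints and group the terms by variable:
$$\Gamma(x^*)-\Gamma(x^t)\le\sum_v\frac{\deg(v)}{|\Phi|}\,\mathbb E\bigl[\langle h_v^t,x_v^*-x_v^t\rangle\mid x^t\bigr].$$
Since $\sum_v\deg(v)=k|\Phi|$, averaging over $t$ gives the lower bound.

Finally, $x_v^{t+1}$ is determined by one sample and by $k$ vectors from time $t$, one of which is $x_v^t$. So $Z$ needs at most $1+k+\dots+k^{T-1}\le k^T$ samples. ∎

### 4.2 Proof of Theorem 3.2, Part 1

Since $(\gamma,\beta)\notin\mathrm{Gap}(\mathcal F)$, there is $\varepsilon>0$ such that $\mathrm{val}(\Phi)\le\beta$ implies $\mathrm{lp}(\Phi)<\gamma-3\varepsilon$. Choose $T$ with $kG\sqrt{2/T}\le\varepsilon$. Then $\mathbb EZ\ge\gamma-\varepsilon$ on YES instances and $\mathbb EZ<\gamma-3\varepsilon$ on NO instances. Average $O(\varepsilon^{-2})$ independent runs and compare the result with $\gamma-2\varepsilon$. This test errs with probability at most $1/10$ and examines $R=O(1)$ samples.

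Implement each sample by an independent uniform ordering of $\mathcal C_n$. The sample is the first constraint in this ordering that is present in $\Phi$ and, in Step 2, contains $v$. It has the required distribution.

Fix the orderings and the times $\tau$. The event that a given sample equals a given constraint is now a conjunction of input literals. Hence so is each possible transcript of the test. There are at most $(|\mathcal C_n|+1)^R$ transcripts, so both the test and its negation have DNFs of polynomial size.

Take $s=O(|\mathcal C_n|)$ independent copies of the test. By Hoeffding's inequality and a union bound, we can fix their randomness so that at least $2s/3$ copies are correct on every input satisfying the promise. Combine the copies using Theorem 2.3. Write each copy, or its negation, as a DNF where it feeds an OR gate and as a CNF where it feeds an AND gate. Merging adjacent gates of the same type gives depth four. ∎

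## 5 Circuit lower bounds for Max-CSP$(\mathcal F)$

This section proves Theorem 3.3 and the vertex cover bound, assuming Theorem 5.2 below.

### 5.1 The torus detection problem

A *twisted hypergraph* consists of a vertex set $V$, a set $E$ of $k$-tuples of distinct vertices, and a permutation $\pi_{e,v}$ of $[N]$ for each $e\in E$ and $v\in e$. It has *girth greater than $2L$* if its vertex–edge incidence graph has no cycle of length at most $4L$.

A *kernel* is a smooth function $K:(\mathbb T^N)^k\to[0,\infty)$ with integral $1$ such that
$$K(Y_1+Z,\dots,Y_k+Z)=K(Y_1,\dots,Y_k)\qquad\text{for all }Z\in\mathbb T^N.\tag{2}$$
Write $B=\max K\ge1$ and $p=1/(2B)$.

Let $X=(X_v)_{v\in V}$ with each $X_v\in\mathbb T^N$. For an edge $e=(v_1,\dots,v_k)$, define its *views* $Y_1,\dots,Y_k$ by $Y_i(s)=X_{v_i}(\pi_{e,v_i}(s))$. Put $K_e(X)=K(Y_1,\dots,Y_k)$.

**Definition 5.1.** For $\theta\in[0,1]$, the distribution $\mathcal D_\theta$ on $\{0,1\}^E$ is sampled as follows. Choose $X$ uniformly. Then keep each edge $e$ independently with probability
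$$\mu_e=p\bigl(1-\theta+\theta K_e(X)\bigr).$$

Note that $p(1-\theta)\le\mu_e\le\frac12$ and $\mathbb E_X\mu_e=p$. Under $\mathcal D_0$, the edges are kept independently with probability $p$.

**Theorem 5.2.** For every kernel $K$ and $\nu\in(0,1)$ there are $C>0$ and $\lambda<1$ with the following property. For every $L\ge2$, every twisted hypergraph of girth greater than $2L$, and every $g:\{0,1\}^E\to\{0,1\}$,
$$\bigl|\mathbb E_{\mathcal D_{1-\nu}}g-\mathbb E_{\mathcal D_0}g\bigr|\le C\,L^2\lambda^L\,\Lambda(g).$$

### 5.2 The host hypergraph

Let $\Phi_0$ be an instance with constraints $C_1,\dots,C_{m_0}$ on the variables $[n_0]$. Put $V=[n_0]\times[t]$. A *lift* of $C_j=(f_j,(u_1,\dots,u_k))$ applies $f_j$ to a tuple $((u_1,r_1),\dots,(u_k,r_k))$. We remember the index $j$ of each lift and call it the *type*.

For $\sigma:V\to[q]$, let $\sigma_u$ be the distribution of $\sigma(u,r)$ for uniform $r\in[t]$. For a sequence $R=(R_1,\dots,R_{m_0})$ of subsets of $[q]^k$, let $P(\sigma,R)$ be the average over $j$ of $\Pr[a\in R_j]$. In the $j$-th term, the coordinates $a_i\sim\sigma_{u_i}$ are independent, where $u_1,\dots,u_k$ are the variables of $C_j$.

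**Lemma 5.3.** For all $\Phi_0$ and $p,\eta\in(0,1)$, there are integers $D,D'$ and a constant $c_0>0$ such that the following holds for all large $t$. With $M=m_0Dt$, there is a set $E$ of lifts such that:

- **(a)** $E$ arises from a list with $Dt$ lifts of each type by deleting at most $\eta pM$ entries.
- **(b)** $E$ has degree at most $D'$ and girth greater than $2L$, where $L=\lfloor c_0\log t\rfloor$.
- **(c)** Keep each $e\in E$ independently with probability $p$. With probability at least $0.99$, the following holds for all $\sigma$ and $R$. The number of kept edges $e$ with $\sigma(e)\in R_{\mathrm{type}(e)}$ is within $2\eta pM$ of $pM\cdot P(\sigma,R)$.

*Proof.* Draw $Dt$ independent uniform lifts of each type, and attach to each an independent coin of bias $p$.

Fix $\sigma$ and $R$. Before any deletion, the count in (c) is a sum of $M$ independent indicators with total mean $pM\cdot P(\sigma,R)$. It deviates by more than $\eta pM$ with probability at most $2e^{-2\eta^2p^2M}$. There are $q^{n_0t}2^{m_0q^k}$ pairs $(\sigma,R)$. For $D\ge n_0\ln q/(\eta p)^2$, the probability that some pair deviates is $o(1)$. So for all but an $o(1)$ fraction of the lists, this probability over the coins is at most $0.01$.

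Delete every entry having a vertex that lies in at least $D'$ other entries. A given vertex lies in at most $m_0D$ other entries in expectation. So the expected number of deletions is at most $kMm_0D/D'$, which is at most $\eta pM/10$ for large $D'$.

Next delete one entry from each cycle of length at most $4L$ in the incidence graph. A cycle of length $2\ell$ is specified by $\ell$ distinct entries and two distinct positions in each. It requires $\ell$ coincidences between disjoint pairs of independent choices, each of probability at most $1/t$. Take $c_0=1/(4\log(k^2m_0D))$. The expected number of short cycles is then at most
$$\sum_{\ell=2}^{2L}(k^2m_0D)^\ell\le2\sqrt t.$$

By Markov's inequality, with probability at least $4/5$ at most $\eta pM$ entries are deleted in total. The deletions change each count in (c) by at most $\eta pM$. So some list satisfies (a), (b) and (c). ∎

By (b), distinct edges of $E$ have distinct vertex sets. They therefore correspond to distinct input bits.

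### 5.3 From an LP solution to a kernel

Fix a rational optimal solution $(x,y)$ of the basic LP for $\Phi_0$, with common denominator $N$. For each variable $u$, choose a labeling $\ell_u:[N]\to[q]$ that takes each value $a$ exactly $Nx_u(a)$ times. For each $j$, choose tuples $a^{j,1},\dots,a^{j,N}\in[q]^k$ among which each $a$ appears exactly $Ny_{C_j}(a)$ times.

Let $u_i$ be the $i$-th variable of $C_j$. The $i$-th marginal of $y_{C_j}$ is $x_{u_i}$, so there is a permutation $\pi_{j,i}$ of $[N]$ with
$$\ell_{u_i}(\pi_{j,i}(s))=a^{j,s}_i\qquad\text{for all }s\in[N].\tag{3}$$
For an edge $e=(v_1,\dots,v_k)$ of type $j$, set $\pi_{e,v_i}=\pi_{j,i}$.

Given $\eta$, let $\delta=\eta/(4N^2)$. Let $\varphi$ be a smooth probability density on $\mathbb T$ supported within distance $\delta$ of $0$. Define the kernel
$$K(Y_1,\dots,Y_k)=\prod_{i=2}^k\prod_{s=1}^N\varphi\bigl(Y_i(s)-Y_1(s)\bigr).$$
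Under the density $K$, the point $Y_1$ is uniform.

For $Y\in\mathbb T^N$, let $\mathrm{top}(Y)$ be the index of its largest coordinate, using representatives in $[0,1)$. Ties have probability zero. Call $Y$ *stable* if the points $0,Y(1),\dots,Y(N)$ are at pairwise distance more than $2\delta$ on the circle. A uniform $Y$ is unstable with probability at most $4\delta N^2=\eta$. By the choice of $\varphi$,
$$Y_1\text{ is stable and }K(Y_1,\dots,Y_k)>0\quad\Longrightarrow\quad\mathrm{top}(Y_i)=\mathrm{top}(Y_1)\text{ for all }i.\tag{4}$$

The kernel determines $p$. We take $E$ from Lemma 5.3 with this $p$ and $\eta$. None of these choices depends on $\nu$.

### 5.4 The value of the instances

**Lemma 5.4.** Let $0<\nu\le\eta<\mathrm{lp}(\Phi_0)/4$, and let $t$ be large. Let $\Phi$ be the instance formed by the kept edges.

1. Under $\mathcal D_0$, with probability at least $0.99$, $\mathrm{val}(\Phi)\le\mathrm{val}(\Phi_0)+8\eta$.
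2. Under $\mathcal D_{1-\nu}$, with probability $1-o(1)$, $\mathrm{val}(\Phi)\ge\mathrm{lp}(\Phi_0)-5\eta$.

*Proof.* For Part 1, take $R_j=f_j^{-1}(1)$. Then $P(\sigma,R)$ is the expected value of a random assignment to $\Phi_0$, in which each $u$ independently receives a value from $\sigma_u$. So it is at most $\mathrm{val}(\Phi_0)$. By Lemma 5.3(c), every assignment satisfies at most $pM(\mathrm{val}(\Phi_0)+2\eta)$ kept edges. Taking $R_j=[q]^k$ shows that at least $pM(1-2\eta)$ edges are kept. Since $\eta\le1/4$, the ratio is at most $\mathrm{val}(\Phi_0)+8\eta$.

For Part 2, consider the assignment $\sigma_X(u,r)=\ell_u(\mathrm{top}(X_{(u,r)}))$. Let $e=(v_1,\dots,v_k)$ have type $j$, and put $\omega_j=\mathbb E_{y_{C_j}}f_j$. If all views of $e$ have top index $s$, then $\mathrm{top}(X_{v_i})=\pi_{j,i}(s)$, and (3) gives $\sigma_X(e)=a^{j,s}$.

Under the density $K$, the index $\mathrm{top}(Y_1)$ is uniform in $[N]$. So (4) gives
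$$\mathbb E_X\bigl[K_e(X)\,f_j(\sigma_X(e))\bigr]\ge\omega_j-\eta.$$
Since $\mu_e\ge p(1-\nu)K_e$, the edge $e$ is kept and satisfied with probability at least $p(\omega_j-2\eta)$.

By Lemma 5.3(a), the expected number of kept and satisfied edges is at least $pM(\mathrm{lp}(\Phi_0)-3\eta)$. The expected number of kept edges is at most $pM$. In both counts, the terms for vertex-disjoint edges are independent, so both have variance at most $kD'M$.

By Chebyshev's inequality, with probability $1-o(1)$ neither count deviates by more than $\eta pM$. In that case
$$\mathrm{val}(\Phi)\ge\frac{\mathrm{lp}(\Phi_0)-4\eta}{1+\eta}\ge\mathrm{lp}(\Phi_0)-5\eta.\qquad∎$$

### 5.5 Proofs of the lower bounds

*Proof of Theorem 3.3.* Choose $\Phi_0$ with $\mathrm{lp}(\Phi_0)\ge\gamma-\varepsilon/2$ and $\mathrm{val}(\Phi_0)\le\beta+\varepsilon/2$. Let $\eta=\nu=\varepsilon/16$ and $t=\lfloor n/n_0\rfloor$, and identify $V$ with a subset of the $n$ variables. Let $\mathcal Y=\mathcal D_{1-\nu}$ and $\mathcal N=\mathcal D_0$, with all input bits outside $E$ set to zero.

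Lemma 5.3(b) gives the first property, and Lemma 5.4 gives the second. For the third, apply Theorem 5.2 to the restriction of $g$ to $E$. Since $L=\lfloor c_0\log t\rfloor$, we have $CL^2\lambda^L\le n^{-c}$ for some $c>0$ and all large $n$. ∎

*Proof of Theorem 1.2, Part 3.* Let $\Phi_0$ be Max-Cut on the complete graph with $r=\lceil4/\varepsilon\rceil$ vertices. Use the LP solution that is uniform on $\{(1,2),(2,1)\}$ for every edge. Thus $N=2$, and we may take $\ell_u$ and $\pi_{j,1}$ to be the identity and $\pi_{j,2}$ to be the swap. Put $\eta=\varepsilon^2/32$ and $t=\lfloor n/r\rfloor$. Construct $K$ and $E$ as above, and then set $\nu=\eta/(100m_0D)$.

Consider $\mathcal D_0$. Let $U\subseteq V$ have density $\alpha\ge\varepsilon/2$, and density $\alpha_u$ in $\{u\}\times[t]$. The average of $\alpha_u\alpha_{u'}$ over $u\ne u'$ is at least
$$\frac{r^2\alpha^2-r\alpha}{r(r-1)}\ge\alpha\Bigl(\alpha-\frac1r\Bigr)\ge4\eta.$$
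Apply Lemma 5.3(c) with $\sigma$ marking $U$, and with each $R_j$ requiring both endpoints to be marked. With probability at least $0.99$, every such $U$ contains a kept edge. Every vertex cover then has size at least $(1-\varepsilon/2)|V|\ge(1-\varepsilon)n$.

Now consider $\mathcal D_{1-\nu}$. Let $U$ be the set of $v$ such that $X_v$ is stable and $\mathrm{top}(X_v)=1$. With probability $1-o(1)$ we have $|U|\ge(\frac12-\eta)|V|$. The two views of an edge $e$ inside $U$ have different top indices. So $K_e=0$ by (4), and $e$ is kept with probability $p\nu$.

The expected number of kept edges inside $U$ is therefore at most $\nu M=\eta t/100$. With probability at least $0.99$ there are at most $\eta t$ of them. The set $V\setminus U$, together with one endpoint of each such edge, is a vertex cover of size at most $(\frac12+\varepsilon)n$.

A correct circuit thus distinguishes $\mathcal D_{1-\nu}$ from $\mathcal D_0$ with constant advantage. Theorems 5.2 and 2.2 give the size bound as before. ∎

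## 6 Hardness of torus detection

We now prove Theorem 5.2. Let $F$ be the multilinear extension of $g$, and let $\mu=(\mu_e)_{e\in E}$ be as in Definition 5.1. Define
$$\Psi(\theta)=\mathbb E_{\mathcal D_\theta}g=\mathbb E_XF(\mu).$$
We will bound $|\Psi'(\theta)|$ for $0\le\theta\le1-\nu$.

Write $\nabla_{v,s}$ for the derivative with respect to the hidden coordinate $X_v(s)$. As before, $\partial_e$ is a derivative of $F$. All functions of $X$ below are smooth on a torus, so integration by parts has no boundary terms.

A *path of length $\ell$* is a sequence $Q=(e_0,u_1,e_1,\dots,u_\ell,e_\ell)$ with $u_j\in e_{j-1}\cap e_j$, $e_j\ne e_{j-1}$ and $u_{j+1}\ne u_j$. It is a non-backtracking walk of $2\ell$ steps in the incidence graph. For $1\le\ell\le L$, the girth assumption implies three facts.

- **(P1)** The edges $e_0,\dots,e_\ell$ are distinct.
- **(P2)** No vertex of $e_\ell\setminus\{u_\ell\}$ lies in any of $e_0,\dots,e_{\ell-1}$.
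- **(P3)** A path of length $L$ is determined by the ordered pair $(e_0,e_L)$.

Indeed, a failure of any of them gives a cycle of length at most $4L$ in the incidence graph. Put
$$\partial_QF=\partial_{e_0}\cdots\partial_{e_\ell}F,\qquad a_e=p\theta K_e(X),\qquad a_Q=\prod_{j=1}^{\ell-1}a_{e_j}.$$

### 6.1 Expanding the derivative along paths

**Lemma 6.1.** There is a constant $C_1=C_1(K)$ such that
$$|\Psi'(\theta)|\le C_1\,\mathbb E_X\sum_{Q\text{ of length }L}a_Q\,|\partial_QF(\mu)|.$$

*Proof.* The function $K-1$ is smooth and has mean zero. Solving Poisson's equation by Fourier series gives a smooth $\psi$ whose Laplacian is $K-1$. Let $B_1$ bound all first derivatives of $\psi$ and $K$ in absolute value. Relabeling coordinates, we obtain
$$K_e-1=\sum_{u\in e}\sum_{s\in[N]}\nabla_{u,s}\,\xi_{e,u,s}.\tag{5}$$
Here $|\xi_{e,u,s}|\le B_1$, and $\xi_{e,u,s}$ depends only on the positions of the vertices of $e$.

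For a path $Q$ and $s\in[N]$, transport $s$ along $Q$ by setting
$$s_1=s,\qquad s_{j+1}=\pi_{e_j,u_{j+1}}\bigl(\pi_{e_j,u_j}^{-1}(s_j)\bigr).$$
If $Q$ has length $\ell$, define
$$I(Q,s)=\mathbb E_X\Bigl[\xi_{e_0,u_1,s}\cdot a_Q\cdot\bigl(\nabla_{u_\ell,s_\ell}a_{e_\ell}\bigr)\cdot\partial_QF(\mu)\Bigr].$$

We will use the chain rule in the following form. Since $\nabla_{w,s}\mu_e=\nabla_{w,s}a_e$, any polynomial $H$ satisfies
$$\nabla_{w,s}\bigl[H(\mu)\bigr]=\sum_{e\ni w}(\nabla_{w,s}a_e)\,\partial_eH(\mu).\tag{6}$$

**Step 1: Paths of length one.** We have
$$\Psi'(\theta)=p\sum_{e_0}\mathbb E_X\bigl[(K_{e_0}-1)\,\partial_{e_0}F(\mu)\bigr].$$
Substitute (5), integrate by parts, and apply (6) to $H=\partial_{e_0}F$. The term $e=e_0$ vanishes because $F$ is multilinear. This gives
$$\Psi'(\theta)=-p\sum_{Q\text{ of length }1}\ \sum_sI(Q,s).$$

**Step 2: Extending a path.** Let $Q$ have length $\ell<L$. For $w\in e_\ell\setminus\{u_\ell\}$, put $s_w=\pi_{e_\ell,w}(\pi_{e_\ell,u_\ell}^{-1}(s_\ell))$. Differentiating (2) in one coordinate of $Z$ gives
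$$\nabla_{u_\ell,s_\ell}a_{e_\ell}=-\sum_{w\in e_\ell\setminus\{u_\ell\}}\nabla_{w,s_w}a_{e_\ell}.$$
By (P2), the factor $\xi_{e_0,u_1,s}\,a_Q$ does not depend on $X_w$. Integrating each term by parts in $X_w(s_w)$ therefore yields
$$I(Q,s)=\sum_{w\in e_\ell\setminus\{u_\ell\}}\mathbb E_X\Bigl[\xi_{e_0,u_1,s}\cdot a_Q\,a_{e_\ell}\cdot\nabla_{w,s_w}\bigl[\partial_QF(\mu)\bigr]\Bigr].$$
Apply (6) to $H=\partial_QF$. The term $e=e_\ell$ again vanishes by multilinearity. Each remaining term is $I(Q',s)$ for the extension $Q'=(Q,w,e)$, and each one-step extension occurs exactly once. Hence
$$I(Q,s)=\sum_{Q'\text{ extends }Q}I(Q',s).$$
This also holds if $Q$ has no extension, in which case both sides are zero.

**Step 3: Conclusion.** By induction, $\Psi'(\theta)=-p\sum_{Q,s}I(Q,s)$, where $Q$ now ranges over the paths of length $L$. We have $|\xi_{e_0,u_1,s}|\le B_1$ and $|\nabla_{u_L,s_L}a_{e_L}|\le B_1$. The lemma follows with $C_1=NB_1^2$. ∎

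### 6.2 Reducing the sum over paths to level two

Set $\kappa=p\nu$ and $\lambda=B/(B+\nu)<1$. For every $X$ and every $\theta\le1-\nu$,
$$\kappa\le\mu_e\le\frac12,\qquad\frac{a_e}{\mu_e}=\frac{\theta K_e}{1-\theta+\theta K_e}\le\lambda.\tag{7}$$

**Lemma 6.2.** For every $X$ and every $\theta\le1-\nu$,
$$\sum_{Q\text{ of length }L}a_Q\,|\partial_QF(\mu)|\le\frac{6L^2\lambda^{L-1}}{\kappa^2}\,\Lambda(g).$$

*Proof.* Let $J\subseteq E$ contain each edge independently with probability $1/L$. Call $Q$ *good* if $e_0,e_L\in J$ and $e_1,\dots,e_{L-1}\notin J$. By (P1), every path is good with probability
$$L^{-2}(1-1/L)^{L-1}\ge\frac1{3L^2}.$$

Fix $J$. Draw independent bits $b_e$ with means $\mu_e$ for $e\notin J$. Let $\mu^{J,b}$ be the vector that equals $\mu$ on $J$ and $b$ outside $J$. Define
$$r_e(1)=\frac{a_e}{\mu_e},\qquad r_e(0)=-\frac{a_e}{1-\mu_e}.$$
By (7), $|r_e|\le\lambda$. For any affine function $H$ of one variable,
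$$\mathbb E[r_e(b_e)H(b_e)]=a_e\bigl(H(1)-H(0)\bigr)=a_eH',\qquad\mathbb E[H(b_e)]=H(\mu_e).$$

Let $Q$ be good. Apply the first identity to its interior edges, and the second to all other edges outside $J$. This gives
$$a_Q\,\partial_QF(\mu)=\mathbb E_b\Bigl[\prod_{j=1}^{L-1}r_{e_j}(b_{e_j})\cdot\partial_{e_0}\partial_{e_L}F(\mu^{J,b})\Bigr].$$
By (P3), different paths have different pairs of end edges. Therefore
$$\sum_{Q\text{ good}}a_Q\,|\partial_QF(\mu)|\le\lambda^{L-1}\,\mathbb E_b\sum_{e\ne e'\in J}\bigl|\partial_e\partial_{e'}F(\mu^{J,b})\bigr|.$$

For fixed $b$, the inner sum involves the multilinear extension of a restriction of $g$, evaluated at a point of $[\kappa,1-\kappa]^J$. By Lemma 2.1 it is at most $2\Lambda(g)/\kappa^2$. Taking the expectation over $J$ proves the lemma. ∎

### 6.3 Putting it together

*Proof of Theorem 5.2.* By Lemmas 6.1 and 6.2, every $\theta\in[0,1-\nu]$ satisfies
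$$|\Psi'(\theta)|\le\frac{6C_1}{\kappa^2\lambda}\,L^2\lambda^L\,\Lambda(g).$$
The constants $C_1$, $\kappa$ and $\lambda$ depend only on $K$ and $\nu$. Integrating from $0$ to $1-\nu$ completes the proof. ∎
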